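\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Biholomorphisms of convex domains]
{Boundary extension of biholomorphisms between convex domains without visibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every biholomorphism between bounded convex domains of $\C^n$
with Dini-smooth boundaries extends to a homeomorphism of the closures. No
strict convexity, finite type or visibility is assumed, and the boundaries may
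contain analytic discs.

We also show that convexity alone is not enough: for every $n\ge3$ there is a
bounded convex domain in $\C^n$ with an automorphism that has no continuous
extension to the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A biholomorphism $F:D\to D'$ between bounded domains of $\C^n$ \emph{extends
homeomorphically} if it is the restriction of a homeomorphism from $\overline D$
onto $\overline{D'}$. If $n=1$ and both domains are convex, this always happens,
by Carath\'eodory's theorem. The problem studied here is whether the same holds
for convex domains in several variables.

Most positive answers come from the geometry of the Kobayashi distance.
Mercer \cite{Me} treated convex domains with a polynomial bound on the flatness
of the boundary in complex directions. Zimmer \cite{Z2} proved continuous
extension when both boundaries are $\mathcal C^{1,\alpha}$ and $D'$ is
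$\C$-strictly convex, and Maitra \cite{Mai} relaxed the smoothness to a Dini
condition. Bracci, Gaussier and Zimmer \cite{BGZ} settled the case of Gromov
hyperbolic convex domains, with no smoothness. The common mechanism is
\emph{visibility}: geodesics whose ends approach two distinct boundary points
must meet a fixed compact set. It was studied by Bharali and Zimmer \cite{BZ}
and by Bracci, Nikolov and Thomas \cite{BNT}, and has recently been established
for strictly convex domains \cite{NS} and for $\C$-strictly convex domains
\cite{CV}.

All of these hypotheses exclude analytic discs from $\partial D'$. Near such a
disc, Kobayashi balls of radius one do not shrink, and a geodesic ray can
oscillate forever. When discs are allowed, the known general result has a
different source and needs much more smoothness. For $\mathcal C^\infty$ convex
domains, $F$ extends to a diffeomorphism of the closures by the theorems of
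Boas--Straube \cite{BS} and Bell--Ligocka \cite{BL}. To our knowledge, the
problem has remained open for convex domains with $\mathcal C^2$ boundary, and
also for arbitrary bounded convex domains. We answer it affirmatively in the
first case and negatively in the second.

\begin{thm}\label{main}
Let $D,D'\subset\C^n$ be bounded convex domains with Dini-smooth boundaries.
Then every biholomorphism $F:D\to D'$ extends to a homeomorphism from
$\overline D$ onto $\overline{D'}$.
\end{thm}

This covers all boundaries of class $\mathcal C^{1,\alpha}$, $\alpha>0$. The
Dini condition serves only to compare the Euclidean distances $\delta_D$ and
$\delta_{D'}$ to the two boundaries, and what we prove is the following.

\begin{thm}\label{general}
Let $D,D'\subset\C^n$ be bounded convex domains with $\mathcal C^1$ boundaries,
and let $F:D\to D'$ be a biholomorphism. Assume that, for some $C_0\ge1$,
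\begin{equation}\label{comparable}
C_0^{-1}\delta_D(z)\le\delta_{D'}(F(z))\le C_0\,\delta_D(z),\qquad z\in D.
\end{equation}
Then $F$ extends to a homeomorphism from $\overline D$ onto $\overline{D'}$.
\end{thm}

Without any smoothness, the analogue of Carath\'eodory's theorem is false, even
for automorphisms.

\begin{thm}\label{counter}
For every $n\ge3$ there are a bounded convex domain $D\subset\C^n$ and a
holomorphic automorphism $\Phi$ of $D$, with $\Phi\circ\Phi=\mathrm{id}$, that
does not extend continuously to $\overline D$.
\end{thm}

Our starting point is the method of \cite{BNT}. There, supporting hyperplanes
and an upper bound of the form $\frac12\log(1/\delta_D)+O(1)$ determine
Kobayashi distances up to an additive constant. A geodesic confined to a thin
collar of the boundary is then shown to be short in the Euclidean sense, by
adding up its displacements at successive heights. We use the same estimates,
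and we also control the displacement height by height, but for the images under
$F$ of radial segments. In \cite{BNT} the displacements are summable because
Kobayashi balls shrink quickly. Here they need not shrink at all, and two new
steps take the place of that fact. First, a Liouville theorem shows that at each
small height $F$ is almost affine in the radial direction, with an error that
tends to zero at no known rate. Second, these errors are multiplied by a large
complex parameter. Convexity keeps the total displacement bounded even then, so
the Schwarz lemma shows that the true displacement is small.

Several tools are borrowed. The rescaling is Frankel's \cite{Fr}. The study of a
model domain through the action of a translation on its Lie algebra of vector
fields goes back to \cite{KMO,BP}. The maps $F_t$ of Section~\ref{sec:criterion}
are a variant of the Loewner chains of Becker \cite{Be} and Pfaltzgraff
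\cite{Pf}, and inserting a complex parameter in order to apply the Schwarz lemma
is a device familiar from holomorphic motions.

The paper is organized as follows. Section~\ref{sec:prel} collects the estimates
we need and reduces Theorem~\ref{main} to Theorem~\ref{general}.
Section~\ref{sec:liouville} contains the Liouville theorem, and
Section~\ref{sec:second} turns it into a bound on the second derivatives of $F$.
In Section~\ref{sec:criterion} we show that this bound forces continuity, which
proves Theorem~\ref{general}. Theorem~\ref{counter} is proved in
Section~\ref{sec:corners}.

\section{Definitions and Preliminaries}\label{sec:prel}

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Hermitian product and
norm of $\C^n$, and $\D$ for the unit disc. The Kobayashi distance and the
Kobayashi--Royden metric of a domain $M$ are $k_M$ and $\kappa_M$, normalized by
$\kappa_\D(0;1)=1$. Affine discs give
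\begin{equation}\label{upper}
\kappa_M(z;v)\le |v|/\delta_M(z).
\end{equation}
If $M$ is convex, then $\delta_M$ is concave on $M$. If in addition $M$ contains
no complex affine line, then $\kappa_M(z;\cdot)$ is a norm, and $M$ is
biholomorphic to a bounded domain (see \cite{BSa}).

\begin{lemma}\label{halfplane}
Let $L$ be holomorphic on a domain $M$, with $\Re L\ge0$. Then, for $z,w\in M$
and $v\in\C^n$,
\[
\Re L(w)\le e^{2k_M(z,w)}\Re L(z),\qquad
|dL(z)v|\le 2\Re L(z)\,\kappa_M(z;v).
\]
If $M$ is convex and $h$ is a positive concave function on $M$, then
$h(w)\le e^{2k_M(z,w)}h(z)$.
\end{lemma}

\begin{proof}
If $L$ is not constant, it maps $M$ into the right half-plane, and the first two
inequalities follow from the Schwarz--Pick lemma. For the last one, take a
complex affine function $L$ with $\Re L\ge h$ on $M$ and $\Re L(z)=h(z)$.
\end{proof}

If $\partial D$ is $\mathcal C^1$, we denote by $\nu_p$ the inner unit normal at
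$p\in\partial D$. The boundary is \emph{Dini-smooth} if the modulus of
continuity $\sigma$ of $p\mapsto\nu_p$ satisfies
$\int_0^1\sigma(t)\,dt/t<\infty$. A bounded domain with Dini-smooth boundary has
$\frac12$-log-growth in the terminology of \cite{BNT}: for each $z_0\in D$,
\begin{equation}\label{loggrowth}
\sup_{z\in D}\Big(k_D(z_0,z)-\frac12\log\frac1{\delta_D(z)}\Big)<\infty .
\end{equation}
This is due to Nikolov and Andreev \cite[Corollary 8]{NA}.

\begin{lemma}\label{depth}
Let $D,D'$ be bounded convex domains that both satisfy \eqref{loggrowth}. Then
every biholomorphism $F:D\to D'$ satisfies \eqref{comparable}. In particular,
Theorem~\ref{general} implies Theorem~\ref{main}.
\end{lemma}

\begin{proof}
Lemma~\ref{halfplane} with $h=\delta_D$, together with \eqref{loggrowth}, gives
\[
k_D(z_0,z)=-\tfrac12\log\delta_D(z)+O(1).
\]
The same holds in $D'$ with base point $F(z_0)$, and
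$k_D(z_0,z)=k_{D'}(F(z_0),F(z))$.
\end{proof}

For a convex domain $D$ with $\mathcal C^1$ boundary and $p\in\partial D$, let
\[
H_p(x):=\Re\langle x-p,\nu_p\rangle
\]
be the height of $x$ above the tangent hyperplane at $p$. Then
$\delta_D\le H_p$ on $D$, with equality at $x$ if $p$ is a boundary point
nearest to $x$. The next lemma says that $\delta_D$ is almost affine wherever
$H_p$ is small. The point $x$ need not be close to $p$.

\begin{lemma}\label{flat}
Let $D$ be a bounded convex domain with $\mathcal C^1$ boundary. There is a
nondecreasing function $\omega$, with $\omega(s)\to0$ as $s\to0$, for which the
following holds. Let $p\in\partial D$, $x\in D$ and $u\in\C^n$, and put
$\eps:=|u|\,\omega(H_p(x)+|u|)$. If
$\eps<\delta_D(x)+\min\{0,\Re\langle u,\nu_p\rangle\}$, then $x+u\in D$ and
\[
|\delta_D(x+u)-\delta_D(x)-\Re\langle u,\nu_p\rangle|\le\eps .
\]
\end{lemma}

\begin{proof}
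Let $\omega(s)$ be the supremum of $|\nu_q-\nu_p|$ over all $p\in\partial D$,
all $x\in D$ with $H_p(x)\le s$, and all boundary points $q$ nearest to $x$.
Consider such triples $(p_j,x_j,q_j)$ with $H_{p_j}(x_j)\to0$, $p_j\to p$ and
$q_j\to q$. Since $|x_j-q_j|\le H_{p_j}(x_j)$, we get $H_p(q)=0$. So the tangent
hyperplane at $p$ supports $D$ at $q$, and $\nu_q=\nu_p$. By compactness and the
continuity of the normal, $\omega(s)\to0$.

The function $t\mapsto\delta_D(x+tu)$ is Lipschitz. If $x+tu\in D$ and $q$ is a
nearest boundary point, then $H_q$ touches $\delta_D$ from above at $x+tu$.
Hence the derivative, where it exists, equals $\Re\langle u,\nu_q\rangle$. For
$0\le t\le1$ this differs from $\Re\langle u,\nu_p\rangle$ by at most $\eps$.
Integrating, we see that $\delta_D(x+tu)$ cannot reach $0$ for $t\le1$, and we
obtain the estimate.
\end{proof}

Finally, we recall the affine rescaling of convex domains; see \cite{Fr} and
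\cite[Section 4]{Z1}.

\begin{thm}\label{frankel}
Let $D$ be a bounded convex domain and $\{z_j\}\subset D$. After passing to a
subsequence, there are complex affine automorphisms $A_j$ of $\C^n$, with
$A_j(z_j)=0$, such that $D_j:=A_j(D)$ converges in the local Hausdorff topology
to a convex domain $M\ni0$ that contains no complex affine line. Every compact
subset of $M$ lies in $D_j$ for large $j$, and $k_{D_j}\to k_M$,
$\kappa_{D_j}\to\kappa_M$ locally uniformly.

If $D'_j\to M'$ is another such sequence and $G_j:D_j\to D'_j$ are
biholomorphisms with $G_j(0)=0$, then a subsequence of $\{G_j\}$ converges
locally uniformly to a biholomorphism $G:M\to M'$.
\end{thm}

\section{A Liouville theorem for model domains}\label{sec:liouville}

In this section we study the domains that arise when a $\mathcal C^1$ convex
domain is rescaled at its boundary, and the maps between them.

\begin{defn}\label{model}
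A \emph{model} is a triple $(M,\mathbf e,P)$, where $M\subset\C^n$ is a convex
domain containing no complex affine line, $\mathbf e\in\C^n$, and $P$ is a
positive continuous function on $M$, such that for all $w\in M$ and all
$\zeta\in\C$ with $\Re\zeta\ge0$,
\[
w+\zeta\mathbf e\in M,\qquad P(w+\zeta\mathbf e)=P(w)+\Re\zeta,\qquad
\kappa_M(w;\mathbf e)\le 1/P(w).
\]
\end{defn}

\begin{thm}\label{liouville}
Let $(M,\mathbf e,P)$ and $(M',\mathbf e',P')$ be models, and let $G:M\to M'$ be
a biholomorphism with $P'\circ G\le CP$ for some constant $C$. Then the vector
$dG(w)\mathbf e$ does not depend on $w\in M$.
\end{thm}

The map $w\mapsto1/w$ of the right half-plane shows that the hypothesis on $G$
is needed.

We regard holomorphic vector fields on $M'$ as maps into $\C^n$, and define $Y$
by $Y(G(w))=dG(w)\mathbf e$. We must show that $Y$ is constant. The hypothesis
gives
\begin{equation}\label{Ybound}
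\kappa_{M'}(x;Y(x))\le \frac1{P(G^{-1}(x))}\le\frac{C}{P'(x)},\qquad x\in M'.
\end{equation}
The field $iY$ is complete, with flow
\begin{equation}\label{flow}
\phi_s(x)=G\big(G^{-1}(x)+is\mathbf e\big),\qquad s\in\R .
\end{equation}
We first treat the direction $\mathbf e'$, by a reflection argument.

\begin{lemma}\label{vertical}
We have $Y(x+\zeta\mathbf e')=Y(x)$ for all $x\in M'$ and $\Re\zeta\ge0$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the set of complete holomorphic vector fields on $M'$.
Since $M'$ is biholomorphic to a bounded domain, classical theorems of H.~Cartan
say that $\mathfrak g$ is a finite-dimensional real vector space and that
$\mathfrak g\cap i\mathfrak g=\{0\}$ (see \cite[Section 5.4]{Ko}). Put
$\mathcal V:=i\mathfrak g$, so that $Y\in\mathcal V$. Let $\mathcal W$ be the
complex space of vector fields $\mathcal V\oplus i\mathcal V$, and let
$Z\mapsto Z^*$ be the conjugation of $\mathcal W$ that fixes $\mathcal V$.

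For real $s$, translation by $is\mathbf e'$ is an automorphism of $M'$. Hence
$Z(\cdot+is\mathbf e')\in\mathcal V$ whenever $Z\in\mathcal V$. Differentiating
at $s=0$, we see that the operator $TZ:=(dZ)\mathbf e'$ satisfies
$iT\mathcal V\subset\mathcal V$. So $T$ is a complex linear endomorphism of
$\mathcal W$, and
\[
Y_\zeta:=\exp(\zeta T)Y
\]
is an entire function of $\zeta$ with values in $\mathcal W$. It takes values in
$\mathcal V$ on the imaginary axis, so the identity principle gives
\begin{equation}\label{reflection}
(Y_\zeta)^*=Y_{-\bar\zeta},\qquad\zeta\in\C .
\end{equation}
By Taylor's formula and analytic continuation,
$Y_\zeta(x)=Y(x+\zeta\mathbf e')$ when $\Re\zeta\ge0$.

Fix a closed ball $K\subset M'$ and $\rho>0$ with
$K-\rho\mathbf e'\subset M'$. Let $x\in K$, $\zeta=t+is$ with $t\ge0$, and
$\theta:=\rho/(\rho+t)$. By convexity, the affine map
\[
y\mapsto\theta(y-is\mathbf e')+(1-\theta)(x-\rho\mathbf e')
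\]
sends $M'$ into itself. It sends $x+\zeta\mathbf e'$ to $x$, and its
differential is multiplication by $\theta$. Using \eqref{Ybound}, we obtain
\[
\kappa_{M'}(x;Y_\zeta(x))
\le\theta^{-1}\kappa_{M'}\big(x+\zeta\mathbf e';Y(x+\zeta\mathbf e')\big)
\le\frac{C(\rho+t)}{\rho\,(P'(x)+t)} .
\]
The right-hand side is bounded for $x\in K$ and $t\ge0$. Since
$Z\mapsto\max_{x\in K}\kappa_{M'}(x;Z(x))$ is a norm on $\mathcal W$, the
function $Y_\zeta$ is bounded on the right half-plane. By \eqref{reflection} it
is bounded on $\C$, and therefore constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $L$ be a complex affine function with $\Re L>0$ on $M'$, and let $\ell$ be
its linear part. Put $q:=\ell\circ Y$ and $a:=\Re\ell(\mathbf e')$. By
Lemma~\ref{vertical}, Lemma~\ref{halfplane} and \eqref{Ybound}, for every $t>0$,
\[
|q(x)|=|q(x+t\mathbf e')|\le 2C\,\frac{\Re L(x)+ta}{P'(x)+t}.
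\]
Letting $t\to\infty$ shows that $q$ is bounded.

We claim that $q$ is real-valued. Suppose that $m:=\sup_{M'}\Im q>0$. Choose
$N>0$ with $Nm/2>a$, and then $x\in M'$ with
\[
m-\Im q(x)\le\tfrac m2\,e^{-2CN}.
\]
For $t>0$, consider the curve $\gamma(s):=\phi_s(x+t\mathbf e')$,
$0\le s\le Nt$. By \eqref{flow}, $P\circ G^{-1}$ is constant along $\gamma$. So,
by \eqref{Ybound}, the Kobayashi speed of $\gamma$ is at most
$C/P'(x+t\mathbf e')\le C/t$, and $\gamma$ stays within distance $CN$ of
$\gamma(0)$. Moreover $q(\gamma(0))=q(x)$, by Lemma~\ref{vertical}. Applying
Lemma~\ref{halfplane} to the function $m+iq$, we get $\Im q\ge m/2$ along
$\gamma$. Since
\[
\frac{d}{ds}\Re L(\gamma(s))=\Re\big(iq(\gamma(s))\big)=-\Im q(\gamma(s)),
\]
it follows that
\[
0<\Re L(\gamma(Nt))\le\Re L(x)+t\,(a-Nm/2).
\]
This is false for large $t$. Hence $\Im q\le0$. The same argument with the flow
$\phi_{-s}$ gives $\Im q\ge0$, and the claim is proved.

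Being holomorphic and real, $q$ is constant. Thus, for $x,y\in M'$, the vector
$v:=Y(x)-Y(y)$ is annihilated by the linear part of every $L$ as above. Since
$M'$ is the intersection of the half-spaces $\{\Re L>0\}$, it contains $x+\C v$.
Therefore $v=0$.
\end{proof}

\section{Second derivatives near the boundary}\label{sec:second}

We now return to bounded domains. Let $D$ be a bounded convex domain with
$0\in D$, and let $F:D\to\C^n$ be locally biholomorphic. For $z\in D$ define a
linear operator $B(z)$ on $\C^n$ by
\begin{equation}\label{defB}
B(z)v:=dF(z)^{-1}\,d^2F(z)(z,v),
\end{equation}
where $d^2F(z)$ is the second differential, a symmetric complex bilinear map.
Thus $B(z)$ is the logarithmic derivative of $dF$ in the radial direction. We
denote by $\|\cdot\|_z$ the operator norm associated with the norm
$\kappa_D(z;\cdot)$.

\begin{prop}\label{little}
Under the hypotheses of Theorem~\ref{general}, and with $0\in D$,
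\begin{equation}\label{littleo}
\delta_D(z)\,\|B(z)\|_z\to0\qquad\text{as }z\to\partial D .
\end{equation}
\end{prop}

\begin{proof}
It is enough to show that every sequence $z_j\to\partial D$ has a subsequence
along which the limit is $0$. We pass to subsequences without comment. Let
$\delta_j:=\delta_D(z_j)$, let $p_j$ be a boundary point nearest to $z_j$, and
write $\nu_j:=\nu_{p_j}$. Let $A_j$, $D_j$ and $M$ be given by
Theorem~\ref{frankel}, and let $\dot A_j$ be the linear part of $A_j$.

\smallskip
\emph{Step 1. The limit is a model.} Put
\[
\mathbf e_j:=\dot A_j(\delta_j\nu_j),\qquad
P_j:=\delta_j^{-1}\,\delta_D\circ A_j^{-1}.
\]
By \eqref{upper}, $\kappa_{D_j}(w;\mathbf e_j)\le1/P_j(w)$. Since $P_j(0)=1$,
the vectors $\mathbf e_j$ are bounded, and we may assume that
$\mathbf e_j\to\mathbf e$. The functions $P_j$ are concave, and
$|\log P_j(w)|\le2k_{D_j}(0,w)$ by Lemma~\ref{halfplane}. So we may assume that
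they converge locally uniformly on $M$ to a positive continuous function $P$.
In the limit, $\kappa_M(w;\mathbf e)\le1/P(w)$.

Fix $w\in M$ and $\zeta$ with $\Re\zeta\ge0$, and let $x_j:=A_j^{-1}(w)$. Then
$\delta_D(x_j)/\delta_j\to P(w)>0$. By Lemma~\ref{halfplane},
\[
H_{p_j}(x_j)\le e^{2k_D(z_j,x_j)}H_{p_j}(z_j)=O(\delta_j).
\]
Hence Lemma~\ref{flat} applies with $u=\zeta\delta_j\nu_j$ and
$\eps=o(\delta_j)$. For large $j$ it gives
\[
w+\zeta\mathbf e_j\in D_j,\qquad
P_j(w+\zeta\mathbf e_j)=P_j(w)+\Re\zeta+o(1).
\]
Thus the open set $M+\zeta\mathbf e$ lies in $\overline M$, and so in $M$ by
convexity. Also $P(w+\zeta\mathbf e)=P(w)+\Re\zeta$. This proves that
$(M,\mathbf e,P)$ is a model.

\smallskip
\emph{Step 2. The radial direction becomes parallel to $\mathbf e$.} Write
$z_j=c_j\nu_j+u_j$ with $c_j\in\C$ and $\langle u_j,\nu_j\rangle=0$. Both
$\{c_j\}$ and $\{u_j\}$ are bounded, and we may assume that $c_j\to c$. Fix
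$N>0$. By Lemma~\ref{flat}, for large $j$ the affine disc
$\{z_j+\lambda\delta_ju_j:|\lambda|<N\}$ lies in $D$, so that
$\kappa_D(z_j;\delta_ju_j)\le1/N$. Therefore $\dot A_j(\delta_ju_j)\to0$, and
\[
X_j:=\dot A_j(\delta_jz_j)\to c\,\mathbf e .
\]

\smallskip
\emph{Step 3. Conclusion.} Apply Step 1 to $D'$ and the points $F(z_j)$, which
tend to $\partial D'$. We obtain affine maps $A'_j$ and a model
$(M',\mathbf e',P')$. By Theorem~\ref{frankel}, we may assume that
$G_j:=A'_j\circ F\circ A_j^{-1}$ converges to a biholomorphism $G:M\to M'$. By
\eqref{comparable}, $P'\circ G\le C_0^2P$. Theorem~\ref{liouville} then gives
$d^2G(0)(\mathbf e,\cdot)=0$. By the chain rule,
\[
\dot A_j\big(\delta_jB(z_j)\big)\dot A_j^{-1}
=dG_j(0)^{-1}\,d^2G_j(0)(X_j,\cdot)
\longrightarrow c\;dG(0)^{-1}\,d^2G(0)(\mathbf e,\cdot)=0 .
\]
The operator norm of the left-hand side with respect to $\kappa_{D_j}(0;\cdot)$
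equals $\delta_j\|B(z_j)\|_{z_j}$. Since these norms converge to the norm
$\kappa_M(0;\cdot)$, the proposition follows.
\end{proof}

\section{A criterion for continuity and the proof of Theorem \ref{general}}
\label{sec:criterion}

Condition \eqref{littleo} comes with no rate, so it cannot simply be integrated
along a radius. The aim of this section is to show that it nevertheless implies
continuity up to the boundary. No smoothness of $\partial D$ is needed for this.

\begin{prop}\label{criterion}
Let $D\subset\C^n$ be a bounded convex domain with $0\in D$, and let
$F:D\to\C^n$ be bounded and locally biholomorphic. If \eqref{littleo} holds,
then $F$ extends continuously to $\overline D$.
\end{prop}

\begin{proof}
Let $\mu$ be the Minkowski functional of $D$, so that $D=\{\mu<1\}$, and put
$\varrho:=1-\mu$. Choose $0<r<R$ with
$\{|z|<r\}\subset D\subset\{|z|<R\}$. Then
\begin{equation}\label{gauge}
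|z|\le R\mu(z)\ \text{ on }\C^n,\qquad
r\varrho\le\delta_D\le R\varrho\ \text{ on }D .
\end{equation}
For $0<\tau\le1/2$ set
\[
\eta(\tau):=\tau+\sup\big\{t\,\|B(w)\|_w:\ 0<t\le\tau,\ w\in D,\
\varrho(w)\ge t/2\big\}.
\]
In this supremum, $t\|B(w)\|_w\le2\varrho(w)\|B(w)\|_w$ is small for $w$ near
$\partial D$, by \eqref{littleo}. On compact subsets of $D$ it is $O(\tau)$.
Hence $\eta(\tau)\to0$ as $\tau\to0$. Fix $\tau$ so small that
$\eta:=\eta(\tau)$ satisfies
\[
\eta\le\tfrac12,\qquad \Lambda:=\frac{r}{64R\eta}>1 .
\]

\smallskip
\emph{Step 1. Linear extrapolation of $F$.} Let
\[
E:=\{(t,z)\in[0,\tau]\times\C^n:\ \mu(z)<1+t/2\}.
\]
For $(t,z)\in E$ we write $w:=(1-t)z$. Then $|z|\le2R$, $w\in D$ and
$\varrho(w)>t/2$. Define
\[
F_t(z):=F(w)+t\,dF(w)z .
\]
Thus $F_0=F$, and for $t>0$ the map $F_t$ is holomorphic on a neighborhood of
$\overline D$. Let $S:=\sup_D|F|$. The Cauchy estimates and \eqref{gauge} give
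$|dF(w)z|\le S|z|/\delta_D(w)\le4RS/(rt)$ for $t>0$. Consequently
\begin{equation}\label{Ftbound}
|F_t(z)|\le S_1:=S(1+4R/r),\qquad (t,z)\in E .
\end{equation}
A direct computation, using \eqref{defB} and $w=(1-t)z$, yields
\begin{equation}\label{derivs}
\frac{\partial F_t}{\partial t}(z)=-\frac t{1-t}\,dF(w)B(w)z,\qquad
dF_t(z)=dF(w)\big(I+tB(w)\big).
\end{equation}
Since $\|tB(w)\|_w\le\eta\le1/2$, we can define on $E$ the vector field
\[
V_t(z):=\frac1{1-t}\big(I+tB(w)\big)^{-1}\,tB(w)z .
\]
It is smooth in $(t,z)$ and holomorphic in $z$. By \eqref{derivs},
\begin{equation}\label{transport}
\frac{\partial F_t}{\partial t}(z)+dF_t(z)V_t(z)=0 ,
\end{equation}
and by \eqref{upper} and \eqref{gauge},
\begin{equation}\label{Vbound}
\kappa_D(w;V_t(z))\le4\eta\,\kappa_D(w;z)\le\frac{8R\eta}{r\,\varrho(w)} .
\end{equation}

\smallskip
\emph{Step 2. The amplified flow.} Fix $a\in D$. For $\lambda\in\C$ with
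$|\lambda|<\Lambda$, let $z_\lambda(t)$ be the maximal solution in $E$ of
\[
z_\lambda'(t)=\lambda\,V_t(z_\lambda(t)),\qquad z_\lambda(0)=a .
\]
We claim that it is defined on all of $[0,\tau]$.

The function $t\mapsto\mu(z_\lambda(t))$ is locally Lipschitz. Let $t$ be a
point where it is differentiable, and put $z:=z_\lambda(t)$. Choose a complex
linear functional $\ell$ with $\Re\ell\le\mu$ on $\C^n$ and
$\Re\ell(z)=\mu(z)$. Then the derivative at $t$ equals
$\Re\ell(\lambda V_t(z))$. The function $L:=1-\ell$ has positive real part on
$D$, and $\Re L(w)=\varrho(w)$ by homogeneity. So Lemma~\ref{halfplane} and
\eqref{Vbound} give
\[
\Big|\frac d{dt}\mu(z_\lambda(t))\Big|
\le2|\lambda|\,\varrho(w)\,\kappa_D(w;V_t(z))
\le\frac{16R\eta|\lambda|}{r}\le\frac14 .
\]
Thus $(t,z_\lambda(t))$ remains in the set
$\{0\le t\le\tau,\ \mu(z)\le\mu(a)+t/4\}$, which is a compact subset of $E$.
The claim follows.

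\smallskip
\emph{Step 3. The Schwarz lemma.} The equation depends holomorphically on
$(z,\lambda)$, so
\[
g(\lambda):=F_\tau(z_\lambda(\tau))
\]
is holomorphic for $|\lambda|<\Lambda$. By \eqref{Ftbound}, $|g|\le S_1$. For
$\lambda=0$ the solution is constant, and $g(0)=F_\tau(a)$. For $\lambda=1$,
equation \eqref{transport} shows that $F_t(z_1(t))$ does not depend on $t$, and
so $g(1)=F(a)$. The Schwarz lemma now gives
\[
|F(a)-F_\tau(a)|=|g(1)-g(0)|\le\frac{2S_1}{\Lambda}
=\frac{128RS_1}{r}\,\eta(\tau).
\]
This bound is independent of $a\in D$. Hence $F_\tau\to F$ uniformly on $D$ as
$\tau\to0$. Each $F_\tau$ is continuous on $\overline D$, so $F$ extends
continuously to $\overline D$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
After translations we may assume that $0\in D$ and $0\in D'$. By
Propositions~\ref{little} and~\ref{criterion}, $F$ extends continuously to
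$\overline D$. The hypotheses of Theorem~\ref{general} are symmetric, so
$F^{-1}$ extends continuously to $\overline{D'}$. By continuity the two
extensions are inverse to each other. This proves Theorem~\ref{general}, and
Theorem~\ref{main} follows by Lemma~\ref{depth}.
\end{proof}

Although visibility was not assumed, it turns out to be preserved, one pair of
points at a time. Following \cite{BNT}, a pair $\{p,q\}$ of distinct boundary
points has \emph{visible geodesics} if some compact subset of the domain meets
every Kobayashi geodesic whose endpoints are close enough to $p$ and $q$.

\begin{cor}
Let $F:D\to D'$ be as in Theorem~\ref{main}, and denote its extension again by
$F$.
\begin{enumerate}
\item A pair $\{p,q\}\subset\partial D$ has visible geodesics if and only if
$\{F(p),F(q)\}$ does.
\item If $\varphi:\D\to\partial D$ is a nonconstant holomorphic map, then so is
$F\circ\varphi:\D\to\partial D'$.
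\end{enumerate}
\end{cor}

\begin{proof}
The first statement holds because $F$ is both a Kobayashi isometry and a
homeomorphism of the closures. For the second, assume that $0\in D$. Then
$F\circ\varphi$ is the uniform limit of the holomorphic maps
$F((1-t)\varphi)$ as $t\to0^+$, and it is nonconstant because $F$ is injective.
\end{proof}

\section{Domains with corners}\label{sec:corners}

In this section we prove Theorem~\ref{counter}. The example rests on a
holomorphic function that is discontinuous at a boundary point, but whose
Hessian is dominated by that of a convex function.

Write $z_1=x+iy$, and let $Q:=\{(z_1,z_2)\in\C^2:\ x>0,\ y>0\}$. On $Q$ define
\[
h(z_1,z_2):=\frac{z_2^2}{z_1},\qquad
\psi(z_1,z_2):=\frac{|z_2|^2}{x}+\frac{|z_2|^2}{y}.
\]

\begin{lemma}\label{dc}
For every $c\in\C$ with $|c|=1$, the function $\psi-\Re(ch)$ is convex on $Q$.
\end{lemma}

\begin{proof}
Let primes denote derivatives at $t=0$ along the real line
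$t\mapsto(z_1+t(a+ib),\,z_2+tZ)$, where $a,b\in\R$ and $Z\in\C$. Put
\[
U:=Z-\frac{az_2}{x},\qquad V:=Z-\frac{bz_2}{y},\qquad
W:=Z-\frac{(a+ib)z_2}{z_1}.
\]
Then
\[
\psi''=\frac{2|U|^2}{x}+\frac{2|V|^2}{y},\qquad h''=\frac{2W^2}{z_1},\qquad
z_1W=xU+iyV .
\]
By the Cauchy--Schwarz inequality,
\[
|z_1|^2|W|^2\le(x^3+y^3)\Big(\frac{|U|^2}x+\frac{|V|^2}y\Big)
\le\tfrac12\,|z_1|^3\,\psi'' .
\]
Hence $|h''|\le\psi''$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Taking the product with a polydisc, we may assume that $n=3$. Let
\[
D:=\big\{z\in Q\times\C:\ |z_1|+\psi(z_1,z_2)+|z_3-h(z_1,z_2)|<1\big\}.
\]
By Lemma~\ref{dc}, the function
\[
\psi+|z_3-h|=\max_{|c|=1}\big(\Re(cz_3)+\psi-\Re(ch)\big)
\]
is convex on $Q\times\C$. So $D$ is a convex domain. It is bounded: on $D$ we
have $|z_1|<1$ and $|z_2|^2\le x\psi<1$, and since $|h|\le\psi$, also
$|z_3|\le|z_3-h|+\psi<1$.

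The holomorphic map
\[
\Phi(z):=\Big(z_1,\ z_2,\ \frac{2z_2^2}{z_1}-z_3\Big)
\]
changes the sign of $z_3-h$. It therefore maps $D$ onto itself, and
$\Phi\circ\Phi=\mathrm{id}$. For $0<t<1/10$, consider the points
\[
a_t:=\big((1+i)t,\,0,\,0\big),\qquad
b_t:=\big((1+i)t,\,\tfrac12\sqrt t,\,0\big).
\]
At $a_t$ we have $\psi=h=0$. At $b_t$ we have $\psi=1/2$ and $h=(1-i)/8$. So
both points lie in $D$, and both tend to the origin as $t\to0$. However,
\[
\Phi(a_t)\to(0,0,0),\qquad \Phi(b_t)\to\Big(0,0,\frac{1-i}4\Big).
\]
Thus $\Phi$ has no continuous extension to $0\in\partial D$.
\end{proof}

\begin{rem}
The origin is the center of the analytic disc $\{(0,0)\}\times\D\subset\partial D$,
along which $\partial D$ has a corner. The discontinuity occurs in the direction
of this disc. Theorem~\ref{main} shows that discs alone cannot produce such
behavior.
\end{rem}

Two cases are not decided by our results. We do not know whether
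Theorem~\ref{counter} has an analogue in $\C^2$, nor whether
Theorem~\ref{general} remains true without \eqref{comparable}.

\end{document}
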